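# An exponential H-theorem for Kac's hard-sphere gas, uniform in the number of particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the relative entropy of Kac's $N$-particle hard-sphere process satisfies $H(F_t)\le Ce^{-\lambda t}H(F_0)$ for every initial density, with $C$ and $\lambda$ independent of $N$. The result extends to hard potentials and fails for Maxwell molecules. We deduce that the hard-sphere process mixes in total variation in time $\Theta(\log N)$ from every configuration. We also derive exponential relaxation for the Boltzmann equation from the particle system, as Kac proposed in 1956.

## 1. Results

Let $\sigma$ be the uniform probability on the Boltzmann sphere
$$\mathbb S_N=\Big\{V\in(\mathbb R^3)^N:\ \sum v_i=0,\ \sum|v_i|^2=3N\Big\}.$$
Write $x_i=|v_i|^2$ and $z_{ij}=v_i-v_j$. For $\omega\in S^2$, obtain $V^{ij,\omega}$ from $V$ by replacing $v_i,v_j$ with $\frac12(v_i+v_j)\pm\frac12|z_{ij}|\omega$. The Kac process $(V_t)$ has generator
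$$\mathcal L\varphi(V)=\frac1N\sum_{i<j}|z_{ij}|^\gamma\int_{S^2}b(\cos\theta)\,[\varphi(V^{ij,\omega})-\varphi(V)]\,d\omega .$$
Here $d\omega$ is the uniform probability and $\theta$ is the angle between $\omega$ and $z_{ij}$. We assume that $b$ is integrable and
$$0<\gamma\le1,\qquad b\ge b_0>0,\qquad \int b\sin^2\theta\,d\omega\le b_1 .$$
*Hard spheres* are the case $\gamma=1$, $b\equiv1$. The operator $\mathcal L$ is self-adjoint in $L^2(\sigma)$. For a probability density $F_0$ with respect to $\sigma$, put $F_t=e^{t\mathcal L}F_0$ and $H(F)=\int F\log F\,d\sigma$.

**Theorem 1.** *There are $C,\lambda>0$, depending only on $\gamma,b_0,b_1$, such that for every $N\ge2$, every probability density $F_0$ and every $t\ge0$,*
$$H(F_t)\le Ce^{-\lambda t}H(F_0).$$

No symmetry, chaoticity, moment bound or regularity is assumed. The constants do not depend on $\int b\,d\omega$. By lower semicontinuity of entropy, the inequality therefore passes to non-cutoff processes obtained as weak limits of those with kernels $b\wedge n$.

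**Theorem 2.** *For hard spheres there are $c,C>0$ such that, as $N\to\infty$ and uniformly in $V_0\in\mathbb S_N$,*
$$\|\mathrm{Law}(V_{c\log N})-\sigma\|_{TV}\to1,\qquad \|\mathrm{Law}(V_{C\log N})-\sigma\|_{TV}\to0 .$$

Let $M$ be the standard Gaussian measure on $\mathbb R^3$.

**Corollary 3.** *There are absolute constants $C,\lambda>0$ such that every energy-conserving solution of the spatially homogeneous hard-sphere Boltzmann equation with mass $1$, momentum $0$ and $\int|v|^2f_0=3$ satisfies*
$$H(f_t|M)\le Ce^{-\lambda t}H(f_0|M).$$

The condition $\gamma>0$ is necessary.

**Proposition 4.** *If $\gamma=0$ and $b\equiv1$, there are densities $F_0^N$ with $H(F_t^N)/H(F_0^N)\to1$ as $N\to\infty$, for every fixed $t$.*

### Previous results

Kac [13] proposed to deduce the relaxation of the Boltzmann equation from $N$-uniform estimates on the particle system. His spectral gap conjecture was proved by Janvresse [12] for the one-dimensional model, and by Carlen, Carvalho and Loss [6] for hard spheres. We use their result.

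> **Spectral gap** [6, main theorem]. For $b\equiv1$ and each $\gamma\in[0,2]$, the spectral gap of $\mathcal L$ on $L^2(\sigma)$ is bounded below uniformly in $N$.

By comparison of Dirichlet forms, the same holds when $b\ge b_0$. Chaotic data away from equilibrium have exponentially large $L^2$ norms, so the gap alone gives relaxation times of order $N$. This is why the question has been reformulated in terms of entropy [17].

For the one-dimensional model, Villani [20] proved entropy decay at a rate of order $1/N$, and at a uniform rate for unphysical collision rates growing quadratically in the velocities. The $1/N$ entropy production bound is sharp (Einav [8]; Gao, Wang and Xia [9]). Carlen, Carvalho and Einav [5] obtained improvements under a priori bounds on the density. Cercignani's conjecture, a linear bound of entropy by entropy production, is false for hard spheres [2]. Theorem 1 is the integrated form of that conjecture, with a prefactor $C$ allowed.

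Mischler and Mouhot [17] proved $N$-uniform relaxation for a class of chaotic data, at rates at best polynomial in time. Their argument goes from the Boltzmann equation to the particles. Heydecker [10] sharpened this approach to pathwise estimates and to uniform-in-time chaos with polynomial rates. Bonetto, Geisinger, Loss and Ried [3] proved exponential entropy decay for a subsystem in contact with a reservoir, and noted that nothing comparable was known for general data. To my knowledge, $N$-uniform exponential entropy decay for hard spheres was open even for chaotic data.

The analogue of Theorem 2 for the one-dimensional walk with constant rates is due to Pillai and Smith [19]; see Jain and Mizgerd [11] for cutoff. For the Boltzmann equation, exponential convergence in norm is known [18, 16]. The new point in Corollary 3 is that the bound is linear in the initial entropy, with universal constants.

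### Plan

Theorem 1 follows from the spectral gap and the next statement, as shown in Section 7.

**Proposition 5.** *There are $\delta\in(0,1)$ and $\Lambda_0\ge1$, independent of $N$, such that if $\Lambda\ge\Lambda_0$ and $F_0\le e^\Lambda$, then $H(F_2)\le(1-\delta)\Lambda$.*

The main idea is to build a heat bath out of the gas itself. Hide each particle with probability $e^{-\varepsilon|v|^2}$. This weight is a collision invariant, so under $\sigma$ the hidden particles are again uniform on a sphere. Villani's heat-flow argument applies on that sphere, and the Gaussian weight absorbs the quadratic rate which that argument requires.

The hidden particles then act as a thermostat, in the spirit of [4]. A two-particle inequality extends the control to all velocities, up to the energy carried by very fast particles. That energy is small after unit time because $\gamma>0$.

## 2. Preliminaries

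Constants $c,C$ depend only on $\gamma,b_0,b_1$ and on any displayed subscripts. We write $\langle h\rangle=N^{-1}\sum h(v_i)$, $x=|v|^2$ and $B_R=\{|v|<R\}$.

**Entropy.** Put $\phi(f,g)=f\log(f/g)-f+g$ and $\Psi(f,g)=(f-g)\log(f/g)$. Both are jointly convex, and
$$(\sqrt f-\sqrt g)^2\le\phi(f,g),\qquad f\log_+\frac f{4g}\le\phi(f,g)\le C(\sqrt f-\sqrt g)^2+f\log_+\frac f{8g}.\tag{2.1}$$
Let $\mathsf E$ be a conditional expectation for a finite measure. Then $g=\mathsf Ef$ minimizes $\int\phi(f,g)$ among functions with $g=\mathsf Eg$. The Gibbs variational principle gives
$$\int f\Phi\le\int\phi(f,\mathsf Ef)+\int f\log\mathsf Ee^\Phi.\tag{2.2}$$
For a finite measure $\nu$, let $\mathrm{Ent}_\nu f=\inf_{c>0}\int\phi(f,c)\,d\nu$. This is increasing in $\nu$. We freely use tensorization of entropy and variance for product measures.

**Dissipation.** Let $P_{ij}F=\int F(V^{ij,\omega})\,d\omega$. This is a conditional expectation, both for $\sigma$ and for Gaussian product measures. Put
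$$\Psi_{ij}F=\tfrac12\int\Psi\big(F(V),F(V^{ij,\omega})\big)d\omega,\qquad D(F)=\frac1N\sum_{i<j}\int|z_{ij}|^\gamma\,\Psi_{ij}F\,d\sigma .$$
Jensen's inequality and $b\ge b_0$ give
$$P_{ij}\,\phi(F,P_{ij}F)\le P_{ij}\Psi_{ij}F,\qquad -\frac d{dt}H(F_t)\ge b_0D(F_t).\tag{2.3}$$

**Comparison with Gaussians.** Let $M_\tau$ be the centred Gaussian with covariance $\tau I$. Let $\rho_{k,\tau}$ be the density of $(\sum v_i,\sum x_i)$ under $M_\tau^{\otimes k}$. The vector $\sum v_i$ is Gaussian, and $\sum x_i-|\sum v_i|^2/k$ is an independent $\tau\chi^2_{3k-3}$ variable. By Stirling's formula, for $k\ge2$ and $\tau\in[\frac12,1]$,
$$\rho_{k,\tau}\le Ck^{-2},\qquad \rho_{k,\tau}\big((0,3\tau k)+k\zeta\big)\ge ck^{-2}e^{-Ck|\zeta|^2}\quad(\zeta\in\mathbb R^4,\ |\zeta|\le c).\tag{2.4}$$
The measure $\sigma$ is $M^{\otimes N}$ conditioned on momentum and energy. Hence its marginal $\sigma^{(k)}$ on $k\le N-2$ particles satisfies
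$$\sigma^{(k)}\le C\Big(\frac N{N-k}\Big)^2M^{\otimes k}.\tag{2.5}$$
Split the particles into two halves and apply Cauchy–Schwarz. For $N\ge4$, $F\le e^\Lambda$ and $h\ge0$, this gives
$$\int\prod_ih(v_i)\,F\,d\sigma\le Ce^\Lambda\Big(\int h^2dM\Big)^{N/2}.\tag{2.6}$$
Note that $F_0\le e^\Lambda$ implies $F_t\le e^\Lambda$ for all $t$.

## 3. Two dynamical estimates

**Lemma 6 (fast particles).** *Let $t\ge1$.*

*(a) For every initial law, $\mathbb E\langle x^2\rangle(V_t)\le C$.*

*(b) Let $N\ge4$, $\Lambda\ge1$, $F_0\le e^\Lambda$ and $K\ge2$. Put*
$$\eta=\min(1,\Lambda/N),\quad y_0=24\log(e/\eta),\quad \alpha=\frac1{48K},\quad w=e^{\alpha\min(x,Ky_0)}.$$
*Then at time $t$,*
$$N\,\mathbb E\langle(x-Ky_0)_+\rangle\le C\Lambda/K,\qquad N\,\mathbb E(\langle w\rangle-9)_+\le C .$$

*Proof.* We use a Povzner-type estimate. Let $y\ge24$ and $\psi(x)=(x-y)_+^2$. A collision with angle $\theta$ and azimuth $\varphi$ changes energies $x\ge x_*$ into
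$$x'=(1-a)x+ax_*+|v\times v_*|\sin\theta\cos\varphi,\qquad x_*'=x+x_*-x',$$
where $a=\sin^2(\theta/2)$. Since $0\le\psi''\le2$, the $\varphi$-average of $\psi(x')+\psi(x_*')-\psi(x)-\psi(x_*)$ is at most
$$\sin^2\theta\,\big[xx_*1_{x+x_*>y}-\tfrac12\psi(x)1_{x_*\le6}\big].$$
For the negative term we used that $\psi(ax+(1-a)x_*)\le a^2\psi(x)$ when $x_*\le y$.

At least half of the particles have energy at most $6$, and their velocities are at distance at least $\sqrt x/2$ from any velocity with $x\ge24$. Also $\langle x\rangle=3$. Hence $m(t)=\mathbb E\langle\psi\rangle$ satisfies
$$m'\le-c\,\mathbb E\langle x^{\gamma/2}\psi\rangle+C\,\mathbb E\langle x^{1+\gamma/2}1_{x>y/2}\rangle .$$
Let $\mathcal E$ be an upper bound for $\sup_t\mathbb E\langle x1_{x>y/2}\rangle$. In the last term, the part where $x$ exceeds a large multiple of $y$ is absorbed by half of the first term. The rest is at most $Cy^{\gamma/2}\mathcal E$. Since $\psi\le x^2$, Hölder's inequality gives $\mathbb E\langle x^{\gamma/2}\psi\rangle\ge m^{1+\gamma/2}\mathcal E^{-\gamma/2}$. Therefore
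$$(m/\mathcal E)'\le-c\,(m/\mathcal E)^{1+\gamma/2}+Cy^{\gamma/2},$$
and so $m(t)\le C\mathcal Ey$ for $t\ge1$. Taking $y=24$ and $\mathcal E=3$ proves (a).

For (b), take $y=y_0$. The function $h=\exp(\frac18x1_{x>y_0/2})$ has $\int h^2dM\le1+C\eta$. By (2.6), Jensen's inequality and $\langle x\rangle=3$, we may take $\mathcal E=C\eta$. The first bound now follows from $(x-y_0)_+^2\ge(K-1)y_0(x-Ky_0)_+$.

We have $w\le\sqrt{e/\eta}$, so the second bound is trivial if $\eta=1$. Otherwise put $s=\sqrt\eta/4$. Then $2sw\le1$ and $\int w\,dM\le2$, so $\int e^{2sw}dM\le e^{8s}$. Since $\Lambda\le4sN$, (2.6) gives $\mathbb Ee^{sN\langle w\rangle}\le Ce^{8sN}$. Thus
$$N\,\mathbb E(\langle w\rangle-9)_+\le Cs^{-1}e^{-sN}\le C/(s^2N)\le C.\qquad∎$$

Next put
$$T=\langle v\otimes v\rangle,\qquad \kappa=9-|T|^2=6-|T-I|^2\in[0,6].$$
If $3-s$ is the largest eigenvalue of $T$, then $3s\le\kappa\le6s$. In particular, $\kappa=0$ exactly when the velocities are collinear.

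**Lemma 7 (non-collinearity).** *For every initial law:*

*(a) $\int_1^2\mathbb P(\kappa(V_t)<r)\,dt\le C\sqrt r+C_rN^{-1/2}$ for $0<r\le1$;*

*(b) $\mathbb E\kappa(V_t)\ge c_N>0$ for $N\ge3$ and $t\ge1$.*

*Proof.* A collision changes $T$ by $\frac1{2N}(|z|^2\omega\otimes\omega-z\otimes z)$, whose squared norm is $|z|^4\sin^2\theta/(2N^2)$. With $\beta=\frac32\int b\sin^2\theta\,d\omega$, this gives
$$\mathcal L\kappa=\frac\beta{N^2}\sum_{i<j}|z_{ij}|^\gamma\Big(Tz_{ij}\cdot z_{ij}-|z_{ij}|^2-\frac{|z_{ij}|^4}{3N}\Big).\tag{3.1}$$
Let $\nu$ be a unit eigenvector of $T$ with eigenvalue $3-s$. Then $Tz\cdot z-|z|^2\ge(2-s)|z|^2-3|z\times\nu|^2$. Moreover
$$N^{-2}\sum_{i<j}|z_{ij}|^2=3,\qquad N^{-2}\sum_{i<j}|z_{ij}\times\nu|^2=s,\qquad |z_{ij}|^2\le6N .$$
By Cauchy–Schwarz, $\mathcal L\kappa\ge c-C(\sqrt\kappa+N^{-1/2})\langle x^2\rangle$. Taylor's formula then yields
$$\mathcal L(re^{-\kappa/r})\le-ce^{-\kappa/r}+(C\sqrt r+C_rN^{-1/2})\langle x^2\rangle .$$
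Integrating over $[1,2]$ and using Lemma 6(a) proves (a).

When $\kappa=0$, the bracket in (3.1) equals $|z_{ij}|^2(2-|z_{ij}|^2/3N)\ge0$. For $N\ge3$ it is positive for some pair, because $|z_{ij}|^2=6N$ forces all other particles to be at rest. By compactness, $\mathcal L\kappa\ge c_N-C_N\kappa$. This gives (b). ∎

## 4. An inequality with quadratic collision rates

The next lemma adapts Villani's heat-flow argument [20] to momentum-conserving collisions with rates vanishing at $z=0$. Its algebraic step is a discrete version of an idea of Desvillettes and Villani [7]. Let $\Delta$ be the Laplace–Beltrami operator of $\mathbb S_k$.

**Lemma 8.** *Let $k\ge3$ and $S>0$. Let $f$ be a probability density on $\mathbb S_k$, bounded above and away from zero. Then*
$$\int\kappa\,\phi(f,1)\,d\sigma\le\frac{12e^{36S}}k\sum_{i<j}\int(|z_{ij}|+|z_{ij}|^2)\,\phi(f,P_{ij}f)\,d\sigma+6H(e^{S\Delta}f)+\frac{CS}kH(f).$$

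*Proof.* **Step 1.** Let $\xi$ be tangent to $\mathbb S_k$ at $V$, so that $\sum\xi_i=0$ and $\sum v_i\cdot\xi_i=0$. We claim that
$$\kappa|\xi|^2\le\frac6k\sum_{i<j}|z_{ij}\times(\xi_i-\xi_j)|^2.\tag{4.1}$$
Take $i,j$ independent and uniform. Then $z_{ij}\times(\xi_i-\xi_j)$ is the difference of $v_i\times\xi_i+v_j\times\xi_j$ and $v_i\times\xi_j+v_j\times\xi_i$, which are orthogonal in $L^2$. Its mean square is therefore at least
$$E|v_i\times\xi_j+v_j\times\xi_i|^2=2E|v_i\times\xi_j|^2+2|E\,v_i\otimes\xi_i|^2-2(E\,v_i\cdot\xi_i)^2 .$$
The last term vanishes. The first equals $2E(3|\xi_j|^2-T\xi_j\cdot\xi_j)\ge\kappa|\xi|^2/(3k)$. This proves (4.1).

**Step 2.** Let $f_s=e^{s\Delta}f$ and $\xi=\nabla\log f_s$. Fix a pair, and write $z=z_{ij}$ and $P=P_{ij}$. Since $P$ is an average over isometries, it commutes with $\Delta$. Hence $u=\phi(f_s,Pf_s)$ satisfies
$$(\partial_s-\Delta)u=-f_s\Big|\nabla\log\frac{f_s}{Pf_s}\Big|^2\le-\frac2{|z|^2}I_{ij},\qquad I_{ij}:=\tfrac14f_s|z\times(\xi_i-\xi_j)|^2 .$$
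Here we kept only the derivatives along the collision sphere, which has radius $|z|/\sqrt2$. Note that $I_{ij}=f_s|\nabla_\omega\log f_s|^2$.

The sharp logarithmic Sobolev inequality on $S^2$ [1, §5.7] reads $Pu\le\frac14PI_{ij}$. For a nonnegative function homogeneous of positive degree, the spherical Laplacian is at most the Euclidean one. So $\Delta|z|\le4/|z|$ and $\Delta|z|^2\le12$; there is no singular part, as $\{z=0\}$ has codimension three. Thus $Y(s)=\int(|z|+|z|^2)u\,d\sigma$ satisfies
$$Y'\le\int\Big(\frac4{|z|}+12\Big)u-\int\Big(\frac2{|z|}+2\Big)I_{ij}\le36Y-2\int I_{ij}.$$
The last step uses $12\le4/|z|+36|z|$ and $\int8u/|z|\le\int2I_{ij}/|z|$. Therefore
$$\int_0^S\!\!\int I_{ij}\,d\sigma\,ds\le\tfrac12e^{36S}Y(0).\tag{4.2}$$

**Step 3.** The entries of $T-I$ are spherical harmonics of degree two, and $|\nabla T|^2\le C/k$. Hence $\Delta\kappa\ge-2|\nabla T|^2\ge-C/k$, and
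$$\frac d{ds}\int\kappa\,\phi(f_s,1)\ge-\int\kappa f_s|\xi|^2-\frac CkH(f).$$
Integrate over $[0,S]$ and apply (4.1) and (4.2). ∎

For $k\ge4$, the Ricci curvature of $\mathbb S_k$ is at least $\frac12$. The Bakry–Émery criterion [1] then gives
$$H(e^{S\Delta}f)\le e^{-S}H(f).\tag{4.3}$$

## 5. From slow particles to all particles

In this section, integrals are with respect to products of $M$ unless stated otherwise. The symbols $\mathrm{Ent}_i$ and $\mathrm{Var}_i$ denote entropy and variance in the variable $v_i$. The symbol $\mathrm{Ent}_i^R$ denotes entropy in $v_i$ for the measure $1_{B_R}M$. Fix $0<\alpha\le\frac14$ and $y>0$, and put $w=e^{\alpha\min(x,y)}$.

**Lemma 9 (two particles).** *Let $R\ge12$, let $G\ge0$ be bounded on $\mathbb R^3\times\mathbb R^3$, and let $u=\sqrt G$. Put*
$$\mathsf d=\int1_{|z_{12}|\ge1}\Psi_{12}G,\qquad \mathsf t=\int(\mathrm{Ent}_1^RG+\mathrm{Ent}_2^RG),$$
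$$\mathsf v=\int(\mathrm{Var}_1u+\mathrm{Var}_2u),\qquad \mathsf v_w=\int\big(w(v_2)\mathrm{Var}_1u+w(v_1)\mathrm{Var}_2u\big).$$
*Then*
$$\int1_{B_5}(v_2)\,\mathrm{Var}_1u\le\mathsf t+2\mathsf d+CR^{-2}\mathsf v,\tag{5.1}$$
$$\int1_{B_5}(v_2)\,\mathrm{Ent}_1G\le C_\alpha(\mathsf d+\mathsf t+\mathsf v_w)+\int G\,(x_1-y)_+ .\tag{5.2}$$

*Proof.* Write $P=P_{12}$, $z=z_{12}$ and $\Omega=B_R^c\times B_5$. On $\Omega$ we have $R/2\le|z|\le2|v_1|$.

**Proof of (5.1).** Let $m$ be the mean of $u$ on $B_R\times B_R$, a set of measure at least $\frac12$. Tensorization and (2.1) give
$$\int_{B_R\times B_R}(u-m)^2\le\mathsf t,\qquad \int(u-m)^2\le3\mathsf v .$$
A sphere of radius $|z|/2$ has at most a fraction $C/|z|^2$ of its area in $B_5$, so $P1_\Omega\le CR^{-2}$. By (2.1) and (2.3),
$$\int_\Omega(u-m)^2\le2\int_{|z|\ge1}(u-Pu)^2+2\int(P1_\Omega)(Pu-m)^2\le2\mathsf d+CR^{-2}\mathsf v .$$
This proves (5.1).

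**Proof of (5.2).** By homogeneity, assume $\int G=1$. Then $\int(u-1)^2\le2\mathsf v$. By (2.1), the left side of (5.2) is at most
$$C\mathsf v+\int_{\mathbb R^3\times B_5}G\log_+(G/8).$$
The mean of $G$ on $B_R\times B_R$ is at most $2$. So by (2.1) and tensorization, the region $v_1\in B_R$ contributes at most $\mathsf t$.

It remains to integrate over $\Omega$. Let $g(v_1)$ be the mean of $G(v_1,\cdot)$ on $B_6$, and put $\ell=\min(\log_+(G/8),x_1,y)$. Then
$$\log_+\frac G8\le(x_1-y)_++\log_+\frac G{4g}+\ell+\log_+(ge^{-x_1}).$$
The first term appears in (5.2). By (2.1), the second contributes at most $\mathsf t$. We estimate the other two.

*The term $\ell$.* Fix a point of $\Omega$ with $\ell>0$, so that $G\ge8e^\ell$. Primes denote values after a collision. Under $d\omega$, the energy $x_1'$ is uniform on an interval centred at $(x_1+x_2)/2$ and contained in $[0,x_1+x_2]$. So with probability at least $\frac12$, both $x_1'$ and $x_2'$ are at least $x_1/4$. Consider such an outcome.

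- If $G'\le\frac12Ge^{-\alpha\ell/8}$, then $G\ell\le C_\alpha\Psi(G,G')$.
- Otherwise $G'>4$, and $G\ell\le C_\alpha e^{\alpha\ell/4}G'\le C_\alpha\min(w(v_1'),w(v_2'))\,(u'-1)^2$.

Collisions preserve $M\otimes M$, so
$$\int_\Omega G\ell\le C_\alpha\mathsf d+C_\alpha\int\min(w(v_1),w(v_2))(u-1)^2 .$$
Write $u-1=(u-\bar u)+(\bar u-1)$, where $\bar u(v_2)$ is the mean of $u$ in $v_1$. Use the weight $w(v_2)$ for the first part and $w(v_1)$ for the second. Since $\int w\,dM\le C$, the last integral is at most $C\mathsf v_w$.

*The term $\log_+(ge^{-x_1})$.* Put $\Phi=\frac141_\Omega\log_+(ge^{-x_1})$ and $a=e^\Phi-1$. Let $\mu$ be $M\otimes M$ restricted to $\mathbb R^3\times B_6$. Let
$$\widetilde P=\frac{P(1_{B_6}(v_2)\,\cdot\,)}{P1_{B_6}(v_2)}$$
be the $\mu$-conditional expectation along collision spheres. Let $\bar a(v_1)$ be the mean of $\widetilde Pa$ over $v_2\in B_6$. Apply (2.2) first with $\widetilde P$ on $\{|z|\ge1\}$, and then with averaging in $v_2$. This gives
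$$\int G\Phi\le\mathsf d+\int G\log(1+\widetilde Pa)\,d\mu\le\mathsf d+\mathsf t+\int g\log(1+\bar a)\,d\mu.\tag{5.3}$$

We claim that $\bar a\le C$. A collision sphere meeting $\Omega$ has $P1_{B_6}(v_2)\ge|z|^{-2}$, so $\widetilde Pa\le P(|z|^2a)$. Let $f$ be the Lebesgue density of $gM$. Then $\int f\,dv\le2$ and
$$|z|^2a\le Cf(v_1)^{1/4}e^{-x_1/16}.$$
Parametrize collisions by $v_1'=v_1-(z\cdot\nu)\nu$, with $\nu\in S^2$. Then $d\omega$ corresponds to $(z\cdot\nu)_+\,d\nu/(\pi|z|)\le d\nu/\pi$, where $d\nu$ is surface measure. For fixed $v_1$ and $\nu$, the variable $z\cdot\nu$ has a bounded density when $v_2\sim M$. Hence the law of $v_1'$ has density at most $C|v_1'-v_1|^{-2}$. By Hölder's inequality with exponents $4$ and $4/3$,
$$\bar a(v_1)\le C\int f(v)^{1/4}e^{-|v|^2/16}|v-v_1|^{-2}\,dv\le C .$$

Now split the last integral in (5.3) according to whether $g>4$. We have $\int\bar a\,d\mu=\int a\,d\mu$ and $a\le g1_{g>4}$. So this integral is at most
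$$C\int g1_{g>4}\le C\int(\sqrt g-1)^2\le C\int(u-1)^2\le C\mathsf v,$$
by convexity of $s\mapsto(\sqrt s-1)^2$. As $\mathsf v\le\mathsf v_w$, this proves (5.2). ∎

**Proposition 10.** *There is an absolute constant $R$ with the following property. Let $n\ge2$, and let $G$ be a bounded probability density with respect to $M^{\otimes n}$, supported in $\{\sum x_i\le6n\}$. Put*
$$\mathcal D(G)=\frac1n\sum_{i<j}\int1_{|z_{ij}|\ge1}\Psi_{ij}G,\qquad \mathcal T(G)=\sum_i\int\mathrm{Ent}_i^RG .$$
*Then*
$$\int G\log G\le C_\alpha\Big[\mathcal D(G)+\mathcal T(G)+\int G\Big(\sum_iw(v_i)-18n\Big)_+\Big]+2\int G\sum_i(x_i-y)_+ .$$

*Proof.* Let $u=\sqrt G$. Wherever $\mathrm{Var}_iu$ or $\mathrm{Ent}_iG$ is nonzero, we have $\sum_{j\ne i}x_j\le6n$, and hence
$$1\le\frac2{n-1}\sum_{j\ne i}1_{B_5}(v_j).\tag{5.4}$$
Insert this into $\mathcal V=\sum_i\int\mathrm{Var}_iu$. Apply (5.1) to each pair, with the other variables fixed. This gives $\mathcal V\le C(\mathcal D+\mathcal T)+CR^{-2}\mathcal V$. Fix $R$ so large that $\mathcal V\le C(\mathcal D+\mathcal T)$.

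Now insert (5.4) into $\int G\log G\le\sum_i\int\mathrm{Ent}_iG$ and apply (5.2). Since $\mathrm{Var}_iu\le\int G\,M(dv_i)$, the weighted variances satisfy
$$\frac1{n-1}\sum_i\int\sum_{j\ne i}w(v_j)\,\mathrm{Var}_iu\le36\,\mathcal V+2\int G\Big(\sum_jw(v_j)-18n\Big)_+ .\qquad∎$$

## 6. Proof of Proposition 5

Let $\Lambda\ge1$. Replacing $F_0$ by $(1-s)F_0+s$ and letting $s\to0$, we may assume that $F_0$ is bounded away from zero. By (2.3),
$$b_0\int_1^2D(F_t)\,dt\le\Lambda-H(F_2).\tag{6.1}$$
Fix $t\in[1,2]$ and write $F=F_t$. Let $\varepsilon>0$ be small, with $e^{-\varepsilon R^2}\ge\frac12$. In Steps 1–3 we assume $N\ge N_0(\varepsilon)$.

**Hiding particles.** Let $\pi$ be a uniform random permutation. We use three probability laws.

- Under $\mathbb P$, $V$ is a sample from $F\sigma$ relabelled by $\pi$. We still write $F$ for the relabelled density.
- Under $\mathbb Q$, $V\sim\sigma$, independently of $\pi$.
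- Under $\mathbb M$, $V\sim M^{\otimes N}$, independently of $\pi$.

Under each law, given $(\pi,V)$, the indices $i$ are independently *hidden* with probability $q(v_i)=e^{-\varepsilon x_i}$. Let $J$ be the hidden set. Then $d\mathbb P/d\mathbb Q=F$. Expectations without a subscript refer to $\mathbb P$.

Put $n=\lceil N/2\rceil$ and $n'=\lceil3N/4\rceil$, and define the following.

- $\mathcal F_k$ is generated by $\pi$, $J$, $(v_i)_{i\notin J}$ and $v_1,\dots,v_k$.
- $\mathcal Z\subset\mathcal F_0$ is generated by $\pi$, $J\cap(n,N]$ and $(v_i)_{i>n,\,i\notin J}$.
- $A\in\mathcal Z$ is the event that at least $N/10$ indices $i>n'$ are hidden.

Under $\mathbb M$, given $\mathcal F_0$, the hidden velocities are independent with law $M_\tau$, where $\tau=(1+2\varepsilon)^{-1}$. By Bayes' formula, on $A$ and for $0\le k\le n'$,
$$r_k:=\frac{d\mathbb Q}{d\mathbb M}\Big|_{\mathcal F_k}=\frac{\rho_{|J_k|,\tau}\big(-\sum_{i\notin J_k}v_i,\ 3N-\sum_{i\notin J_k}x_i\big)}{\rho_{N,1}(0,3N)}\le C,\qquad J_k=J\cap(k,N].\tag{6.2}$$
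For $\mathcal Z\subset\mathcal F\subset\mathcal F_{n'}$ we may therefore define
$$h(\mathcal F)=\mathbb E\Big[1_A\log\frac{d\mathbb P}{d\mathbb M}\Big|_{\mathcal F}\Big].$$
This is increasing in $\mathcal F$.

### Step 1. Hiding loses little entropy

We prove that
$$\mathbb E[1_A\log F]-h(\mathcal F_0)\le\Xi:=C_\varepsilon D(F)+C\Lambda\big(\sqrt\varepsilon+\mathbb P(\kappa<\sqrt\varepsilon)\big)+C.\tag{6.3}$$

The weight $\prod_{i\in J}q(v_i)$ depends only on the total energy of $J$. So under $\mathbb Q$, given $\mathcal F_0$, the vector $(v_i)_{i\in J}$ is uniform on the sphere fixed by its momentum and energy. Let $P_J$ be the average over this sphere. The left side of (6.3) equals
$$\mathbb E_{\mathbb Q}[1_A\,\phi(F,P_JF)]-\mathbb E[1_A\log r_0].\tag{6.4}$$

Put $U=N^{-1}\sum_{i\notin J}(1+x_i)$. By Lemma 6(a), $\mathbb EU\le C\varepsilon$. Let $A'=\{U\le c\sqrt\varepsilon\}$ with $c$ small. Then $A'\in\mathcal F_0$, $A'\subset A$, and $\mathbb P(A'^c)\le C\sqrt\varepsilon$.

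*The first term of (6.4).* On $A'$ we have $|J|\ge N/2$. Centring and rescaling by a factor in $[\frac12,2]$ maps the hidden sphere onto $\mathbb S_{|J|}$. Let $\kappa_J$ be the value of $\kappa$ at the image. Then $|\kappa_J-\kappa(V)|\le CU\le\sqrt\varepsilon/2$.

Apply Lemma 8 and (4.3), conditionally on $\mathcal F_0$, to $F/P_JF$ with $S=\log(1/\varepsilon)$. Multiply by $1_{A'}P_JF$ and take the $\mathbb Q$-expectation. A pair lies in $J$ with probability $q(v_i)q(v_j)\le e^{-\varepsilon|z_{ij}|^2/2}$, and
$$(|z|+|z|^2)\,e^{-\varepsilon|z|^2/2}\le C_\varepsilon|z|^\gamma .$$
Also $\mathbb E_{\mathbb Q}\,\phi(F,P_JF)\le H(F)\le\Lambda$. Using (2.3), we obtain for $N\ge N_0(\varepsilon)$
$$\mathbb E_{\mathbb Q}[1_{A'}\,\kappa_J\,\phi(F,P_JF)]\le C_\varepsilon D(F)+7\varepsilon\Lambda .$$
On $A'\cap\{\kappa\ge\sqrt\varepsilon\}$ we have $\kappa_J\ge\sqrt\varepsilon/2$. Let $E$ be the complementary event. Since $\phi(F,P_JF)\le\Lambda F+F/P_JF+P_JF$,
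$$\mathbb E_{\mathbb Q}[1_E\,\phi(F,P_JF)]\le\Lambda\,\mathbb P(E)+2 .$$
So the first term of (6.4) has a bound of the form $\Xi$.

*The second term of (6.4).* We have $\mathbb E[1_A/r_0]\le e^\Lambda$. By Jensen's inequality, the event $A\setminus A'$ contributes at most $\Lambda\,\mathbb P(A'^c)+1$.

Put $\zeta=N^{-1}\sum_{i\in J}(v_i,x_i-3\tau)\in\mathbb R^4$. On $\mathbb S_N$,
$$\zeta=\frac1N\sum_{i=1}^NX_i,\qquad X_i=(0,3-3\tau)-1_{i\notin J}\,(v_i,x_i-3\tau).$$
Thus $|\zeta|\le C(\varepsilon+U)\le C$, and $\mathbb E|\zeta|^2\le C\varepsilon$. On $A'$, (2.4) gives $-\log r_0\le C+CN|\zeta|^2$. It therefore suffices to show that
$$N\,\mathbb E|\zeta|^2\le C\sqrt\varepsilon\,\Lambda .$$
This is clear if $\Lambda\ge N$, so let $\eta=\Lambda/N<1$. Under $\mathbb M$ the $X_i$ are centred, with $\mathbb E_{\mathbb M}|X_i|^2e^{|X_i|/4}\le C\varepsilon$. By (2.6), each coordinate $\zeta^a$ satisfies
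$$\mathbb Ee^{\pm sN\zeta^a}\le Ce^{\Lambda+C\varepsilon s^2N}\qquad(0<s\le\tfrac18).$$
Hence $\|\zeta\|_{L^2(\mathbb P)}\le C(\eta/s+\varepsilon s)$. Choosing $s=\frac18\min(1,\sqrt{\eta/\varepsilon})$, we get
$$\mathbb E|\zeta|^2\le C\min(\eta^2+\varepsilon\eta,\ \varepsilon)\le C\sqrt\varepsilon\,\eta .$$
This proves (6.3).

### Step 2. The hidden particles act as a thermostat

On $A$, let $G$ be the conditional density of $(v_1,\dots,v_n)$ given $\mathcal Z$, with respect to $M^{\otimes n}$. It is bounded, by (6.2), and supported in $\{\sum x_i\le6n\}$. We prove that
$$\mathbb E[1_A\mathcal T(G)]\le C\Xi,\qquad \mathbb E[1_A\mathcal D(G)]\le D(F).\tag{6.5}$$

By (6.2) and (6.3), $h(\mathcal F_{n'})\le\mathbb E[1_A\log F]+C\le h(\mathcal F_0)+C\Xi$. By the chain rule,
$$d_k:=h(\mathcal F_k)-h(\mathcal F_{k-1})=\mathbb E\big[1_A1_{k\in J}\,H\big(\mathrm{Law}(v_k\mid\mathcal F_{k-1})\,\big|\,M_\tau\big)\big]\ge0 .$$
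For $k<n'$, exchanging the labels $k$ and $k+1$, and changing $\pi$ accordingly, preserves $\mathbb P$, $A$ and $\mathcal F_{k-1}$. So $d_k$ is also the corresponding quantity for $v_{k+1}$ given $\mathcal F_{k-1}$. Convexity of relative entropy gives $d_k\le d_{k+1}$. Hence $d_n\le C\Xi/(n'-n+1)\le C\Xi/N$.

Given $\mathcal F_{n-1}$, on the event $n\in J$, the law of $v_n$ is proportional to $G(v_1,\dots,v_{n-1},\cdot)\,qM$. Since $q\ge\frac121_{B_R}$,
$$d_n=\mathbb E\Big[1_A\int\mathrm{Ent}_{qM}\,G(v_1,\dots,v_{n-1},\cdot)\,dM^{\otimes(n-1)}\Big]\ge\frac12\,\mathbb E\Big[1_A\int\mathrm{Ent}_n^RG\Big].$$
Symmetry among the first $n$ labels proves the first bound in (6.5).

For the second, consider the convex functional $\rho\mapsto\frac12\iint\Psi(\rho(\omega),\rho(\omega'))\,d\omega\,d\omega'$ of a density on $S^2$. For $i<j\le n$, the quantity $\mathbb E[1_A\int1_{|z_{ij}|\ge1}\Psi_{ij}G]$ is the expectation, on $A\cap\{|z_{ij}|\ge1\}$, of this functional of the conditional density of $z_{ij}/|z_{ij}|$. The conditioning is on $\mathcal Z$, $v_i+v_j$, $|z_{ij}|$ and the other velocities among the first $n$.

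Conditioning further on all $v_l$ with $l\ne i,j$ can only increase the expectation. It is therefore at most $2D(F)/(N-1)$. Summing over pairs proves (6.5).

### Step 3. Conclusion for large $N$

By the same symmetry and convexity argument (Han's inequality),
$$\frac1k\,\mathbb E\,H\big(\mathrm{Law}(v_1,\dots,v_k\mid\pi)\,\big|\,M^{\otimes k}\big)$$
is nondecreasing in $k$. By (2.5) it is at most $(\Lambda+C)/n'$ at $k=n'$. Since $N-n\le\frac23n'$, data processing gives
$$h(\mathcal Z)\le\tfrac23\Lambda+C .$$
Restricting to $A$ costs at most $1/e$ here, because $s\log s\ge-1/e$.

The chain rule gives $h(\mathcal F_0)\le h(\mathcal F_n)=h(\mathcal Z)+\mathbb E[1_A\int G\log G]$. Apply Proposition 10 with $y=Ky_0$ and $\alpha$ as in Lemma 6(b). Note that $(\sum_{i\le n}w(v_i)-18n)_+\le N(\langle w\rangle-9)_+$. By Lemma 6(b) and (6.5),
$$\mathbb E\Big[1_A\int G\log G\Big]\le C_K\Xi+C\Lambda/K .$$
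Finally, $H(F)\le\mathbb E[1_A\log F]+\Lambda\,\mathbb P(A^c)$. With (6.3), these bounds give, for every $t\in[1,2]$,
$$H(F_2)\le H(F_t)\le\Big(\frac23+\frac CK\Big)\Lambda+C_K\Big[C_\varepsilon D(F_t)+\Lambda\big(\sqrt\varepsilon+\mathbb P(\kappa(V_t)<\sqrt\varepsilon)\big)+1\Big].$$
Integrate over $[1,2]$, using (6.1) and Lemma 7(a). Choose $K$ large, then $\varepsilon$ small, then $N_0$ and $\Lambda_0$ large. For $N\ge N_0$ and $\Lambda\ge\Lambda_0$ we obtain
$$H(F_2)\le\tfrac34\Lambda+C\big(\Lambda-H(F_2)\big).$$
Thus $\Lambda-H(F_2)\ge\Lambda/(4+4C)$, as required.

### Step 4. The remaining values of $N$

If $N=2$, then $P_{12}F=1$ and $D(F)\ge H(F)$, so the claim follows from (2.3).

Let $3\le N<N_0$. Since $\log F\le\Lambda$ and $\kappa\le6$, Lemma 7(b) gives
$$c_N\Lambda\le\mathbb E[\kappa\log F]+6(\Lambda-H(F))\le\int\kappa\,\phi(F,1)\,d\sigma+6+6(\Lambda-H(F_2)).$$
Apply Lemma 8 with $S$ so small that $CS/N\le c_N/2$. The heat kernel at time $S$ is bounded, so $H(e^{S\Delta}F)\le C_N$. Integrating over $t\in[1,2]$ and using (6.1),
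$$\tfrac12c_N\Lambda\le C_N(\Lambda-H(F_2))+C_N .$$
Only finitely many $N$ are involved, so we may enlarge $\Lambda_0$ and decrease $\delta$. ∎

## 7. Proof of Theorem 1

Let $F=F_0$ have finite entropy $H$. Put $E_0=\{F<e\}$, and $E_k=\{e^k\le F<e^{k+1}\}$ for $k\ge1$. When $p_k=\int_{E_k}F\,d\sigma$ is positive, define
$$F^{(k)}=F1_{E_k}/p_k\le e^{\Lambda_k},\qquad \Lambda_k=k+1+\log(1/p_k).$$

**A bound with an additive constant.** We have $\sum kp_k\le H+1$. Comparison with a geometric law gives $\sum p_k\log(1/p_k)\le\frac\delta2\sum kp_k+C$. By convexity and Proposition 5,
$$H(F_2)\le(1-\delta)\sum_kp_k(\Lambda_0+\Lambda_k)\le(1-\delta/2)H+C .$$
Iterating, we find $\lambda_1,C_1>0$ such that every density satisfies
$$H(F_t)\le2e^{-\lambda_1t}H(F_0)+C_1.\tag{7.1}$$

**Removing the constant.** This step plays the role of Rothaus's lemma for logarithmic Sobolev inequalities. Let $\lambda_0$ be the uniform spectral gap, and fix $k_0\ge2$. On $\{F\ge e^{k_0}\}$ we have $\phi(F,1)\ge\frac12F\log F$. Hence
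$$\sum_{k\ge k_0}kp_k\le2H,\qquad p:=\sum_{k\ge k_0}p_k\le2H/k_0.\tag{7.2}$$
The function $g=F1_{F<e^{k_0}}-1$ has mean $-p$, and $\|g\|_2^2\le4e^{k_0}H$ by (2.1). With $U_k=p_kF^{(k)}_t$,
$$F_t-1=e^{t\mathcal L}g+\sum_{k\ge k_0}U_k .$$

The function $\Theta(a)=|a|\log(1+|a|)$ is convex and satisfies
$$\phi(1+a,1)\le2\Theta(a),\qquad \Theta(a+a')\le2\Theta(a)+2\Theta(a'),\qquad \Theta(a)\le a^2 .$$
Using convexity with the weights $k^{-2}$, whose sum is below $1$, we get
$$H(F_t)\le4\big(4e^{k_0-2\lambda_0t}H+p^2\big)+4\sum_{k\ge k_0}\int U_k\big(\log(1+U_k)+2\log k\big)\,d\sigma .$$
Since $\log F_t^{(k)}\le\Lambda_k$,
$$\log(1+U_k)\le1+\big(\log F_t^{(k)}-\log(1/p_k)\big)_+\le1+\frac{k+1}{\Lambda_k}\log_+F_t^{(k)} .$$
By (7.1) applied to $F^{(k)}$,
$$\int U_k\log(1+U_k)\,d\sigma\le p_k\big[2(k+1)e^{-\lambda_1t}+C_1+2\big].$$
Together with (7.2), this gives
$$H(F_t)\le C\Big(e^{k_0-2\lambda_0t}+e^{-\lambda_1t}+\frac{\log k_0}{k_0}\Big)H(F_0).$$
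Choose $k_0$, and then $t=t_*$, so that the factor is at most $\frac12$. Iteration and monotonicity of entropy give $H(F_t)\le2\cdot2^{-t/t_*}H(F_0)$. ∎

## 8. Proof of Theorem 2

**Lower bound.** At least $N/2$ particles start with $x_i\le6$. Until its first collision, each of them collides at rate at most $5$. A collision affects at most two of them. So the time until all of them have collided stochastically dominates a sum of independent exponential variables with rates $10l$, $1\le l\le N/4$.

This sum has mean at least $\frac1{10}\log N-C$ and bounded variance. Before that time, some velocity equals its initial value, which is a $\sigma$-null event. This proves the lower bound.

**Upper bound.** We show that after time $O(\log N)$ the law has polynomially bounded entropy, apart from an event of small probability.

Call $V$ *$\varrho$-spread* if, for every line in $\mathbb R^3$, at least $\varrho N$ velocities are at distance at least $\varrho$ from it. For a line at distance $a$ from the origin, the squared distances have mean at least $\kappa/6+a^2$ and mean square at most $8(\langle x^2\rangle+a^4)$. By the Paley–Zygmund inequality and Lemmas 6(a) and 7(a), there is $\varrho\in(0,1)$ such that, for large $N$ and every $V_0$,
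$$\int_1^2\mathbb P(V_t\text{ is }\varrho\text{-spread})\,dt\ge\tfrac12.\tag{8.1}$$

**Lemma 11.** *There are $c_*,p>0$, depending only on $\varrho$, with the following property. Let $V$ be $\varrho$-spread, and let $W$ be a subspace of the tangent space at $V$, of dimension $k\ge1$. Call a pair active if $|z_{ij}|\ge c_*$ and $|z_{ij}\times(\xi_i-\xi_j)|\ge N^{-p}$ for some unit $\xi\in W$. Then at least $c_*Nk$ pairs are active.*

*Proof.* Let $\epsilon=\varrho/10$ and $c_*\le\epsilon^2/6$, and suppose the conclusion fails. Let $B$ be the set of indices lying in at least $\epsilon N$ active pairs. Then $|B|\le\epsilon k/3\le\epsilon N$. Since $3|B|<k$, some unit $\xi\in W$ vanishes on $B$.

By spreadness we can successively choose three *anchors*, labelled $1,2,3$, with these properties:

- they lie outside $B$ and have energy at most $3/\epsilon$;
- no pair of them is active;
- $|z_{12}|\ge\varrho$, and $v_3$ is at distance at least $\varrho$ from the line through $v_1$ and $v_2$.

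For $c_*$ small, all heights of the anchor triangle are at least $2c_*$.

Put $\tilde\xi_i=\xi_i-a-sv_i$, with $a\in\mathbb R^3$ and $s\in\mathbb R$ chosen so that $\tilde\xi_1=0$ and $\tilde\xi_2\perp z_{12}$. This does not change the products $z_{ij}\times(\xi_i-\xi_j)$. Call a vector *small* if its norm is at most $N^{C-p}$, with $C$ independent of $p$. The inequality
$$|\xi|\,|z\times z'|\le|z'|\,|z\times\xi|+|z|\,|z'\times\xi|\qquad(\xi,z,z'\in\mathbb R^3)$$
gives the following rule. Suppose the pairs $ij$ and $il$ are inactive and have length at least $c_*$, and the triangle $v_iv_jv_l$ has area bounded below. If $\tilde\xi_j$ and $\tilde\xi_l$ are small, then so is $\tilde\xi_i$.

Clearly $\tilde\xi_2$ is small, and by the rule so is $\tilde\xi_3$. The rule next applies to every $i$ forming no active pair with an anchor. Indeed, if $v_i$ is within $c_*$ of an anchor, use the other two anchors. Otherwise use the two that span the largest triangle with $v_i$. This covers all but $3\epsilon N$ indices.

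Finally, by spreadness, every $i\notin B$ has two suitable partners among the indices just covered. So $\tilde\xi_i$ is small for all $i\notin B$. But $\xi$ is tangent and vanishes on $B$, so $1=\sum_{i\notin B}\xi_i\cdot\tilde\xi_i$. This is a contradiction for large $p$. ∎

Realize each collision by rotating $z_{ij}$ with an independent Haar-distributed $O\in SO(3)$, keeping $v_i+v_j$ fixed. This is a linear isometry of $\mathbb S_N$.

We define subspaces $W_t$, starting from the whole tangent space, of dimension $d=3N-4$. When an active pair collides, choose a coordinate axis whose infinitesimal rotation $X$, acting on that pair, gives a vector $XV$ with projection on $W$ of norm at least $N^{-p}/4$. Replace $W$ by $W\cap(XV)^\perp$. At every collision, active or not, then transport $W$ by the isometry.

Let $L_t$ be the time spent in spread configurations up to time $t$. By Lemma 11, $(\dim W_t)\,e^{c_*^2L_t}$ is a supermartingale. By (8.1) and the Markov property, $\mathbb Ee^{-c_*^2L_t}\le Ce^{-ct}$. Cauchy–Schwarz gives
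$$\mathbb P(W_t\ne\{0\})\le C\sqrt N\,e^{-ct/2}.$$
The total collision rate is at most $CN$. So for $t_1=C\log N$ with $C$ large, the event
$$E=\{W_{t_1}=\{0\}\text{ and at most }N^2\text{ collisions occur by time }t_1\}$$
has probability $1-o(1)$, uniformly in $V_0$.

Fix a list of at most $N^2$ pairs, $d$ positions in the list, and an axis for each of these positions. There are at most $e^{CN^3}$ such choices. Each pair collides at rate at most $3$. So on the event that a given list occurs, the law of its rotations is at most $e^{3t_1}$ times Haar measure.

At the chosen positions, replace $O_l$ by $O_le^{s_lX_l}$, with $s$ uniform on the torus $\mathbb T^d$. This preserves Haar measure. On $E$, for the positions and axes selected above, the map from $s$ to the final configuration has Jacobian at least $(N^{-p}/4)^d$ at $s=0$. Indeed, its partial derivatives are the transported vectors $XV$, and each has a component of norm at least $N^{-p}/4$ orthogonal to the earlier ones.

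This map is polynomial of degree at most $d$ in the variables $(\cos s_l,\sin s_l)$. By Milnor's bound [14], a real algebraic set in $\mathbb R^{2d}$ defined by polynomials of degree at most $d$ has at most $d(2d-1)^{2d-1}$ components. Hence each configuration has at most $N^{CN}$ regular preimages.

The sphere $\mathbb S_N$ has area at most $N^{CN}$. Apply the area formula on the part of the torus where the Jacobian is at least $(N^{-p}/4)^d$, and sum over the choices. We obtain
$$\mathbb P(V_{t_1}\in\cdot\,,\,E)\le e^{CN^3}\sigma .$$
So the law of $V_{t_1}$ given $E$ has entropy at most $CN^3$. By Theorem 1 and Pinsker's inequality,
$$\|\mathrm{Law}(V_{t_1+t})-\sigma\|_{TV}\le o(1)+CN^{3/2}e^{-\lambda t/2}.\qquad∎$$

## 9. Proofs of Corollary 3 and Proposition 4

**Corollary 3.** Assume $H(f_0|M)<\infty$, and suppose first that $f_0$ has compact support. Sample $N$ independent velocities from $f_0$, then centre and rescale them onto $\mathbb S_N$. This map sends $M^{\otimes N}$ to $\sigma$, so the resulting density satisfies $H(F_0)\le NH(f_0|M)$.

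For these initial data, the one-particle marginal $f_t^N$ converges weakly to $f_t$ [10, Theorem 1.7(i)]. Superadditivity of entropy, (2.5) and Theorem 1 give
$$\lfloor N/2\rfloor\,H(f_t^N|M)\le H(F_t)+C\le Ce^{-\lambda t}NH(f_0|M)+C .$$
Let $N\to\infty$ and use lower semicontinuity.

For general $f_0$, truncate to large balls and renormalize the mass, momentum and energy. The truncations converge in $L^1((1+|v|^2)dv)$, and their relative entropies converge. Energy-conserving solutions depend continuously on the initial datum in this norm [15]. Lower semicontinuity again gives the result. ∎

**Proposition 4.** Let $E_k$ be the event that some $k$ particles carry at least half of the energy. The explicit formula for $\rho_{N-k,1}$ gives, for each fixed $k\ge1$,
$$\log\sigma(E_k)=-\big(\tfrac32\log2+o(1)\big)N .$$
Take $F_0=1_{E_1}/\sigma(E_1)$. Form a set of particles by starting with the most energetic one and adding every particle that collides with a member. The energy of this set never decreases. When $\gamma=0$, its expected size at time $t$ is at most $e^t$. Hence $\mathbb P(V_t\in E_k)\ge1-e^t/k$, and
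$$H(F_t)\ge(1-e^t/k)\log\frac1{\sigma(E_k)}-\log2 .$$
Divide by $H(F_0)=-\log\sigma(E_1)$. Let $N\to\infty$ and then $k\to\infty$. ∎
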